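\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ldim}{\operatorname{ldim}}
\newcommand{\rdim}{\operatorname{rdim}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\numberwithin{equation}{section}

\begin{document}

\title{Noncommutative curves over division rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification.} Primary 14A22; Secondary 16S38, 16K40}

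\begin{abstract}
We study graded domains of linear growth over a division ring $D$ which need not act centrally. When $D$ is finite over its center (with a finiteness condition in positive characteristic), we prove that such a curve is either birational to a noncommutative projective line or has a function field finite over its center. This yields Artin's conjecture for noncommutative surfaces fibered over a curve. We then show that the dichotomy fails in arbitrarily large genus for general $D$: every irreducible complex plane curve of degree at least three has a noetherian noncommutative form, over the free field, whose function field has center $\CC$ and which is not birational to a noncommutative projective line.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In this paper a bimodule over two division rings is called {\it finite} if its left and right dimensions, written $\ldim$ and $\rdim$, are both finite.

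\subsection{Motivation}
Noncommutative curves over a central field are well understood \cite{AS}, \cite{RV}, \cite{Ku}, and their function fields are close to being commutative. The generic fiber of a noncommutative ruled surface is a curve of another kind, since the function field of the base does not act centrally on it. It is a {\it noncommutative projective line} $\mathbb{P}^{nc}(M)$, built from a bimodule $M$ over a pair of division rings \cite{VdB}, \cite{CN}. Nyman \cite{Ny} characterized these lines among abelian categories by the existence of a helix.

This raises the question of which other curves exist once the base is allowed to be noncentral. The question bears on Artin's conjecture \cite{Ar}, according to which a noncommutative surface is birationally ruled unless its function field is finite over its center. A new kind of curve over a function field in one variable would be a new kind of surface. We work in the following generality.

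\begin{definition}
A {\it curve over a division ring $D$} is a graded domain $A=\bigoplus_{n\geq 0}A_n$, generated by $A_0=D$ and $A_1\neq 0$, such that each $A_n$ is a finite $D$-bimodule and $\ldim A_n$ and $\rdim A_n$ are $O(n)$. Its {\it function field} $Q(A)$ is the degree zero part of its graded ring of fractions.
\end{definition}

We impose no chain condition and no homological condition. When the base is central, the basic result is due to Artin and Stafford \cite[Theorem 0.1]{AS}:

\begin{theorem} \label{thm.as}
If $D$ is finite-dimensional over a field which is central in $A$, then $Q(A)$ is finite over its center.
\end{theorem}

For a noncentral base, the work of Chan and Nyman \cite{CN}, Nyman \cite{Ny} and Ryder \cite{Ry} concerns curves which are assumed to have genus zero, either by construction or through the Euler sequences of a helix.

\subsection{The main theorems}
Our first theorem shows that, over a centrally finite base, genus zero is forced as soon as the conclusion of Theorem \ref{thm.as} fails. As in commutative geometry, birationality is understood relative to the base. We allow the base to be replaced by a commensurable division ring (Definition \ref{def.birational}).

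\begin{theorem} \label{thm.one}
Let $D$ be a division ring finite over its center $K$. If $K$ has characteristic $p>0$, assume $[K:K^p]<\infty$. Let $A$ be a curve over $D$. Then either
\begin{enumerate}
\item $Q(A)$ is finite over its center, or
\item $A$ is birational to a noncommutative projective line $\mathbb{P}^{nc}(M)$, where $M$ is a bimodule of type $(2,2)$ or $(1,4)$ over centrally finite division rings.
\end{enumerate}
If (1) fails, then $Q(A)$ is Morita equivalent to the quotient ring of $E[t;\sigma]$, of $E[y;\delta]$, or of a crossed product $E*D_\infty$ with the infinite dihedral group, for a centrally finite division ring $E$.
\end{theorem}

When $K$ is a function field in one variable, this is Artin's dichotomy for every noncommutative surface which has a curve over $K$ as generic fiber. Here is a concrete form of that statement.

\begin{corollary} \label{cor.artin}
Let $R$ be a finitely generated domain of quadratic growth over a perfect field $k$. Suppose $R$ contains a transcendental element $x$ such that, for each $r\in R$, the $k[x]$-bimodule generated by $r$ is finitely generated on both sides. Then the quotient division ring of $R$ is finite over its center or is a function field of a noncommutative projective line.
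\end{corollary}

Over an arbitrary division ring one also has commutative curves with scalars extended to $D$. The function field of such a curve has the original function field in its center. One might therefore expect every curve either to be a line or to be governed by a commutative curve in its center. Our second theorem shows that this is false.

\begin{theorem} \label{thm.two}
Let $X\subset\mathbb{P}^2_\CC$ be an irreducible curve of degree $d\geq 3$ with homogeneous coordinate ring $B$, and let $D$ be the free field over $\CC$ on a countably infinite set. There is a curve $A$ over $D$, containing $B$ as a graded subring, such that multiplication gives bijections $B\otimes_\CC D\rightarrow A\leftarrow D\otimes_\CC B$ and
\begin{enumerate}
\item $A$ is noetherian, and each nonzero graded ideal contains $A_n$ for $n\gg0$,
\item the center of $Q(A)$ is $\CC$,
\item $A$ is not birational to a noncommutative projective line, and
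\item if $X$ is smooth of genus $g$, then ${\sf proj}\,A$ is hereditary and $\Ext^1(\mathcal{O},\mathcal{O})$ has left dimension $g$ over $D$.
\end{enumerate}
\end{theorem}

Here ${\sf proj}\,A$ is the category of finitely generated graded right $A$-modules modulo right-bounded ones, and $\mathcal{O}$ is the image of $A$. Theorem \ref{thm.two} does not conflict with Artin's conjecture, since the base is a free field.

\subsection{Organization of the paper}
Section \ref{sec.prelim} collects facts about function fields and sets up an isoperimetric argument. The latter adapts Hamidoune's method of atoms \cite{Ha}, which was applied to field extensions in \cite{BSZ}. In Section \ref{sec.lines} we recall noncommutative projective lines and derive a numerical obstruction to being birational to one. We prove Theorem \ref{thm.one} in Sections \ref{sec.affine} and \ref{sec.one}. There we record bimodules by their supports in a group of field automorphisms, as is done for Galois orders \cite{FO}, and show that this group has at most linear growth.

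In Section \ref{sec.forms} we construct the curves of Theorem \ref{thm.two}. The ingredients are the linearization of forms by generalized Clifford algebras, familiar from the theory of Ulrich modules \cite{BH}, and Cohn's theory of free fields \cite{Co}. Their properties are established in Section \ref{sec.two}. Section \ref{sec.app} contains the proof of Corollary \ref{cor.artin}.

\section{Preliminaries} \label{sec.prelim}

\subsection{Function fields}
Let $A$ be a curve over $D$ and fix $0\neq z\in A_1$. If nonzero elements $a,b\in A_i$ satisfied $aA\cap bA=0$, then $\rdim A_{n+i}\geq 2\rdim A_n$ for all $n$, which is impossible. It follows from this and its mirror image that the nonzero homogeneous elements form a left and right Ore set. We write the ring of fractions as $\bigoplus_{n\in\ZZ}Q_n$, where $Q_0=Q=Q(A)$ and $Q_n=Qz^n$.

\begin{lemma} \label{lem.fg}
For some $n$, the set $A_nz^{-n}$ generates $Q$ as a division ring.
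\end{lemma}

\begin{proof}
Put $V=A_1z^{-1}$ and $\sigma(q)=zqz^{-1}$. Then $1\in V$ and $A_nz^{-n}=V\sigma(V)\cdots\sigma^{n-1}(V)$. The division ring $Q^{(n)}$ generated by this set is also generated by $V,\ldots,\sigma^{n-1}(V)$, and $Q=\bigcup Q^{(n)}$. If $v\in\sigma^n(V)$ is not in $Q^{(n)}$, then the sum $A_nz^{-n}+A_nz^{-n}v$ is direct, so $\ldim A_{n+1}\geq 2\ldim A_n$. This cannot happen for every $n\geq1$. Hence $\sigma(Q^{(n)})\subset Q^{(n)}$ for some $n\geq 1$, and then $Q=Q^{(n)}$.
\end{proof}

\begin{lemma} \label{lem.units}
A homomorphism from a simple right Ore domain $\Lambda$ to a simple artinian ring $\Sigma$ sends nonzero elements to units.
\end{lemma}

\begin{proof}
The torsion submodule of $\Sigma_\Lambda$ is a left ideal of $\Sigma$, say $\Sigma e$. Its annihilator in $\Lambda$ is an ideal, and is nonzero because $e$ is torsion. So $\Sigma e=0$. Thus right multiplication by a nonzero element of $\Lambda$ is injective on $\Sigma$, hence bijective.
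\end{proof}

\subsection{Hulls} \label{sec.hulls}
Let $K$ be a division subring of $Q$ and let $N\subset Q_e$ be a finite $K$-subbimodule. For a finite-dimensional right $K$-subspace $V$ of some $Q_n$, put
$$
\partial V=\rdim VN-\rdim V.
$$
Then $\partial(qV)=\partial V$ for every nonzero homogeneous $q$. We call $qV$ a {\it translate} of $V$. Since $(V\cap W)N\subset VN\cap WN$, we have
\begin{equation} \label{eq.submod}
\partial(V+W)+\partial(V\cap W)\leq\partial V+\partial W.
\end{equation}
Suppose $\partial$ takes no negative values. By (\ref{eq.submod}), the spaces minimizing $\partial$ among those containing a given $V$ are closed under intersection. We call the smallest one the {\it hull} $h(V)$. The number $\partial h(V)$ is monotone in $V$, and $h(qV)=qh(V)$. In particular, if $V$ is stable under left multiplication by a division subring of $Q$, then so is $h(V)$.

\section{Noncommutative projective lines} \label{sec.lines}

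\subsection{Definitions}
We follow \cite[Section 3]{Ny}. Let $M$ be a $D_0$-$D_1$-bimodule all of whose iterated duals $M^{i*}$, $i \in \ZZ$, are finite. Assume that $M$ is {\it 2-periodic}, which means that $m_i=\rdim M^{i*}$ depends only on the parity of $i$. The $\ZZ$-algebra $H=\mathbb{S}^{nc}(M)$ is generated by the bimodules $H_{i,i+1}=M^{i*}$ subject to the relations $\sum_s\phi_s\otimes\phi_s^*$, where $(\phi_s)$ is a right basis of $M^{i*}$ and $(\phi_s^*)$ is the dual basis. It is the coordinate ring of $\mathbb{P}^{nc}(M)$.

The algebra $H$ has linear growth when $m_0m_1=4$, and {\it line} will always refer to this case. After shifting indices, $(m_0,m_1)$ is $(2,2)$ or $(1,4)$. We call an index {\it of rank one} if we are in type $(2,2)$ or if it is even. Put $w_l=1$ if $l$ has rank one and $w_l=1/2$ otherwise, so that $m_{l+1}w_{l+1}=2w_l$. By \cite[Theorem 3.4]{Ny} the sequences
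$$
0\rightarrow H_{il}\rightarrow H_{i,l+1}\otimes H_{l+1,l+2}\rightarrow H_{i,l+2}\rightarrow0
$$
are exact. Therefore, for $i$ of rank one and $l\geq i-1$,
\begin{equation} \label{eq.dims}
\rdim H_{il}=w_l(l-i+1).
\end{equation}

\begin{definition} \label{def.birational}
A division ring $Q$ is a {\it function field of $\mathbb{P}^{nc}(M)$} if the components $H_{ij}$ with $i,j$ of rank one can be embedded in $Q$, compatibly with addition and multiplication, so that the following holds. For each finite $Y\subset Q$ and each $j$ of rank one, there are $c\in Q^\times$ and $i$ of rank one with $cY\subset H_{ij}$.

A curve $A$ over $D$ is {\it birational to $\mathbb{P}^{nc}(M)$} if $Q(A)$ is a function field of $\mathbb{P}^{nc}(M)$ in such a way that it contains a nonzero finite $D$-$H_{00}$-subbimodule.
\end{definition}

The first half of the definition says that $Q$ is the degree zero part of the ring of fractions, as in \cite{CN}. The second half holds in particular when $H_{00}=D$.

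\subsection{Two constructions}
Let $H$ be a positively graded $\ZZ$-algebra whose rings $H_{ii}$ are simple artinian. Suppose it is generated by bimodules $H_{i,i+1}$, finitely generated on both sides, subject to relations $R_i\subset H_{i,i+1}\otimes H_{i+1,i+2}$. Call $H$ {\it nondegenerate} if each $R_i$ is an invertible bimodule and the natural map $H_{i,i+1}^*\otimes R_i\rightarrow H_{i+1,i+2}$ is bijective.

This property is preserved on passing to $\bigoplus\epsilon_iH_{ij}\epsilon_j$ for nonzero idempotents $\epsilon_i\in H_{ii}$. If the $H_{ii}$ are division rings, then a generator of $R_i$ identifies $H_{i+2,i+2}$ with $H_{ii}$, and $H_{i+1,i+2}$ with $H_{i,i+1}^*$. Hence $H\cong\mathbb{S}^{nc}(H_{01})$; compare \cite[Section 4.1]{VdB}.

For commutative $E$, the next result is essentially known (see \cite{CN}, \cite{Ra}, \cite{Ry}).

\begin{proposition} \label{prop.lines}
Let $E$ be a division ring.
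\begin{enumerate}
\item If $\sigma$ is an automorphism of $E$ and $\delta$ is a $\sigma$-derivation, then $E(t;\sigma,\delta)$ is a function field of a line with $H_{00}=E$.
\item Let $\Lambda=E*D_\infty$ be a crossed product in which $D_\infty$ acts faithfully on the center of $E$, and let $\Sigma$ be its quotient ring. Let $u_0,u_1$ be units representing the two generating reflections, and put $E_i=E\oplus Eu_i$. Then one of the $E_i$ contains an idempotent $\epsilon$, primitive in $\Sigma$, such that $\epsilon\Sigma\epsilon$ is a function field of a line with $H_{00}=\epsilon E_i\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), let $H_{ij}$ be the space of polynomials of degree at most $j-i$. The element $t\otimes1-1\otimes t$ spans an invertible bimodule of relations. Modulo these relations, tensors of length $n$ are spanned by $n+1$ words. So there are no further relations, and $H$ is nondegenerate.

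For (2), note that $\Lambda$ is simple noetherian and that $E_i$ is simple artinian, of length $l_i\leq2$. We may assume $l_0\geq l_1$. Read subscripts of $E$ and $u$ modulo $2$ and put
$$
\tilde H_{ij}=E_iE_{i+1}\cdots E_j=\bigoplus_{l=i}^jE_iu_{i+1}u_{i+2}\cdots u_l\subset\Lambda.
$$
We have $\tilde H_{i,i+1}\otimes_{E_{i+1}}\tilde H_{i+1,i+2}=E_i\otimes_EE_{i+1}\otimes_EE_i$. In this bimodule, the relation
$$
r_i=1\otimes1\otimes1-u_i\otimes1\otimes u_i^{-1}
$$
commutes with $E$ and satisfies $u_ir_i=-r_iu_i$, so it generates an invertible $E_i$-bimodule. It allows us to move a letter $u$ two places to the left across a $1$. Hence every tensor reduces to a combination of the words displayed in $\tilde H_{ij}$, and the $r_i$ are defining relations. Since $\{1,u_i\}$ is a right basis of $\tilde H_{i,i+1}$ and $\{1,u_i^{-1}\}$ is a left basis of $\tilde H_{i+1,i+2}$, the algebra $\tilde H$ is nondegenerate.

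Choose primitive idempotents $\epsilon_i\in E_i$ and put $H_{ij}=\epsilon_i\tilde H_{ij}\epsilon_j$. Then $H\cong\mathbb{S}^{nc}(H_{01})$ with $(m_0,m_1)=(2l_1/l_0,2l_0/l_1)$. The ring $\Sigma$ has dimension two over the quotient division ring of $E[(u_0u_1)^{\pm1}]$, so it has length at most two. Thus $\epsilon_i$ is primitive in $\Sigma$ whenever $l_i=2$. If $l_0=l_1=1$, then $\Lambda$ is the coproduct of two division rings over $E$, hence a domain \cite[Chapter 5]{Co}. In all cases $\epsilon_i$ is primitive in $\Sigma$ for $i$ of rank one.

Matrix units now identify the spaces $\epsilon_i\Sigma\epsilon_j$, for $i,j$ of rank one, with $\epsilon_0\Sigma\epsilon_0$. The condition on denominators holds because $\epsilon_0\Lambda\epsilon_0$ is an order in $\epsilon_0\Sigma\epsilon_0$ and $\bigcup_{i\text{ even}}H_{ij}=\epsilon_0\Lambda\epsilon_j$.
\end{proof}

\subsection{An obstruction}
The following lemma is the rank one case of Grothendieck splitting (compare \cite[Section 10]{CN}). We give a direct proof valid for all division rings.

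\begin{lemma} \label{lem.split}
Let $Q$ be a function field of a line. In the following, all indices have rank one.
\begin{enumerate}
\item If $Y\subset Q$ is a nonzero finite-dimensional right $H_{00}$-subspace, then there are $q\in Q^\times$ and $j$ with $YH_{0l}=qH_{jl}$ for $l\gg0$.
\item If $x\in Q$ and $xH_{j'l}\subset H_{jl}$ for $l\gg0$, then $x\in H_{jj'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i$ have rank one, and let $I$ be a nonzero graded submodule of $e_iH=\bigoplus_{l\in\ZZ}H_{il}$. Let $\tilde I_l$ consist of those $x\in H_{il}$ with $xH_{ll'}\subset I$ for $l'\gg0$. Let $j$ be minimal with $\tilde I_j\neq0$, and choose $0\neq a\in\tilde I_j$. We claim that $j$ has rank one and that $\tilde I_l=aH_{jl}$ for all $l$ of rank one.

Put $T=e_iH/\tilde I$. For $l\geq i-1$ there is a complex
$$
T_l\rightarrow T_{l+1}\otimes H_{l+1,l+2}\rightarrow T_{l+2}
$$
whose first map $y\mapsto\sum y\phi_s\otimes\phi_s^*$ is injective and whose second map is surjective. Hence the numbers $v_l=\rdim T_l/w_l$ satisfy $v_l+v_{l+2}\leq2v_{l+1}$. An infinite concave sequence of nonnegative numbers is nondecreasing. On the other hand, (\ref{eq.dims}) gives $v_{j-1}=j-i$ and $v_j\leq j-i+1-1/w_j$. So $w_j=1$, and $v_l=j-i$ for all $l\geq j-1$. Thus $\rdim\tilde I_l=l-j+1$ for $l\geq j$ of rank one, and the claim follows.

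For (1), choose $c$ with $cY\subset H_{i0}$ and apply the claim to $I=cYH$. Since $aH_{jl}\subset I$ for $l\gg0$, we may take $q=c^{-1}a$.

For (2), let $x\neq0$. Then $j\leq j'$ by (\ref{eq.dims}). Choose $0\neq b\in H_{jj'}$, and then $c\neq0$ with $c,\,cxb^{-1}\in H_{ij}$, so that $cx\in H_{ij'}$. Apply the claim to $I=cH$. Comparing dimensions in large degree shows that $\tilde I$ begins in degree $j$. Hence $cx\in\tilde I_{j'}=cH_{jj'}$.
\end{proof}

\begin{corollary} \label{cor.obstruction}
Let $A$ be a curve over $D$. Suppose that, for $n=0,1,2$, every $D$-subbimodule of $Q_n$ of finite left dimension lies in $A_n$. If $A$ is birational to a line, then $\rdim A_2=2\rdim A_1-1$.
\end{corollary}

\begin{proof}
Let $N\subset Q$ be a nonzero finite $D$-$H_{00}$-bimodule. For $n=0,1,2$ put $D_{(n)}=z^{-n}Dz^n$ and $Y_n=z^{-n}A_nN$, a finite $D_{(n)}$-$H_{00}$-bimodule. By Lemma \ref{lem.split}(1), $Y_nH_{0l}=q_nH_{j_nl}$ for $l\gg0$. For $n\geq n'$, Lemma \ref{lem.split}(2) gives
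\begin{equation} \label{eq.inclusion}
z^{-n}A_{n-n'}z^{n'}\subset q_nH_{j_nj_{n'}}q_{n'}^{-1}.
\end{equation}
The cases $n=n'$ show that the right-hand side is a $D_{(n)}$-$D_{(n')}$-bimodule. It has finite left dimension, because right multiplication by a nonzero element of $Y_{n'}H_{0l}$ embeds it in $Y_nH_{0l}$. By hypothesis, (\ref{eq.inclusion}) is therefore an equality. Hence $\rdim A_{n-n'}=j_{n'}-j_n+1$, and the result follows.
\end{proof}

\section{Reduction to the affine case} \label{sec.affine}
In this section $A$, $D$ and $K$ are as in Theorem \ref{thm.one}, and bimodules and dimensions are over $K$. A finite bimodule is a module of finite length over the commutative ring $K\otimes_\ZZ K$. A simple one is a field $L$ generated by the images of two embeddings $\alpha,\beta:K\rightarrow L$ of finite degree, and we denote it by ${}_\alpha L_\beta$.

\begin{lemma} \label{lem.balanced}
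Every finite bimodule $N\subset Q_n$ satisfies $\ldim N=\rdim N$.
\end{lemma}

\begin{proof}
Primary decomposition gives $N=\bigoplus_\lambda N^\lambda$, where each composition factor of $N^\lambda$ has $\ldim/\rdim=\lambda$. By multiplicativity of field degrees, the composition factors of $N^\lambda\otimes_KN'^{\lambda'}$ have ratio $\lambda\lambda'$. If $A_1^\lambda\neq0$, then $A_n^{\lambda^n}\neq0$ for all $n$, since $A$ is a domain. Linear growth forces $\lambda=1$. So $A_n=A_n^1$ for all $n$. Now choose a nonzero homogeneous $a\in A$ with $Na\subset A$. Then $N^\lambda aK\subset A^\lambda$, so that $N^\lambda=0$ for $\lambda\neq1$.
\end{proof}

\begin{lemma} \label{lem.affine}
The division ring $Q$ is generated by a finite bimodule.
\end{lemma}

\begin{proof}
Let $C$ be the centralizer of $K$ in $Q$. Each $Q_n$ is a simple $Q$-$K$-bimodule with endomorphism ring $C$. For a field extension $L/K$, the $Q$-$L$-subquotients of $Q_n\otimes_KL$ therefore correspond, via $Q_n\otimes_C-$, to the subquotients of the left regular module of $C\otimes_KL$. Suppose $L/K$ is finite and let $Z$ be the center of $C$. Then $C\otimes_KL=C\otimes_Z(Z\otimes_KL)$ is a product of artinian rings, each with a single simple module. So every composition factor of $Q_n\otimes_KL$ occurs both as a subbimodule and as a quotient.

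Take $n$ as in Lemma \ref{lem.fg} and a simple subbimodule ${}_\alpha L_\beta$ of $A_n$. Since $\Hom_K(L,K)\cong L$ as an $L$-module, adjunction gives
$$
\Hom_{K\text{-}K}({}_\alpha L_\beta,Q_n)\cong\Hom_{Q\text{-}L}(Q\otimes_\alpha L,\,Q_n\otimes_\beta L).
$$
This group is nonzero. By the first paragraph there is also a nonzero map $Q_n\otimes_\beta L\rightarrow Q\otimes_\alpha L$. Applying $Q_{-n}\otimes_Q-$ and the same adjunction, we find a copy $N'$ of ${}_\beta L_\alpha$ in $Q_{-n}$. The finite bimodule $A_nN'$ generates $Q$, because $az^{-n}=(aw)(z^nw)^{-1}$ for $a\in A_n$ and $0\neq w\in N'$.
\end{proof}

\begin{proposition} \label{prop.linear}
Let $N\subset Q$ be a finite bimodule containing $1$.
\begin{enumerate}
\item We have $\rdim N^j=O(j)$.
\item The dimensions of the division subrings of $Q$ which contain $K$ and are finite bimodules are bounded.
\end{enumerate}
\end{proposition}

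\begin{proof}
Define $\partial$ using $N$ as in Section \ref{sec.hulls}. It is nonnegative since $1\in N$. Choose $a\neq0$ with $Na\subset A_c$. Then $\ldim A_nN\leq\ldim A_{n+c}$, so Lemma \ref{lem.balanced} gives $\partial A_n\leq\rdim A_{n+c}-\rdim A_n$. Hence there is a constant $b$ with $\partial A_n\leq b$ for infinitely many $n$. Each finite-dimensional $V\subset Q$ has a translate in $A_n$ for all large $n$. Therefore
\begin{equation} \label{eq.bound}
\partial h(V)\leq b\quad\text{for all }V.
\end{equation}
If $R\subset Q$ is a subring containing $N$, then $(W\cap R)N/(W\cap R)$ embeds in $WN/W$. So $h(V)$ lies in the ring generated by $V$ and $N$.

By (\ref{eq.bound}), $\partial h(N^i)$ takes a constant value $\kappa$ for $i\geq i_0$. Put $V=N^{i_0}$ and $W=h(NV)$. Every space containing a translate of $V$ has $\partial\geq\kappa$. We show by induction that $\partial(N^jW)\leq\kappa$. The space $N^jW$ is left $K$-stable. Hence $N^{j+1}W$ is obtained from it by successively adding the translates $wN^jW$, for $w$ in a right basis of $N$. Each translate meets the preceding sum in a space containing $wV$. By (\ref{eq.submod}), the bound $\kappa$ persists at each step.

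Now choose $e$ with $W\subset N^e$. Then
$$
N^jW\subset N^{j+e}\subset N^{j+e+1}\subset N^jWN^{e+1}.
$$
Since $\partial(YN)\leq\rdim N\cdot\partial Y$ for every $Y$, the codimension of the first term in the last is bounded independently of $j$. This proves (1).

For (2), we may assume that $N$ generates $Q$ and that $Q$ is not itself finite. If $E$ is such a division ring, then $h(E)$ is a finite bimodule and a left $E$-space. The quotient $h(E)N/h(E)$ is nonzero, since otherwise $N$ would generate a finite-dimensional ring. By Lemma \ref{lem.balanced} and (\ref{eq.bound}), $\ldim E\leq b$.
\end{proof}

\begin{corollary} \label{cor.centralizer}
If $Q$ is not finite over its center, then the centralizer $C$ of $K$ in $Q$ is finite-dimensional over $K$.
\end{corollary}

\begin{proof}
Suppose $C$ is infinite-dimensional. By Proposition \ref{prop.linear}(2), it has a finitely generated infinite-dimensional $K$-subalgebra. This subalgebra has linear growth by Proposition \ref{prop.linear}(1). A finitely generated prime algebra of linear growth is a finite module over a finitely generated central subalgebra \cite{SW}. So $C$ contains an element $x$ transcendental over $K$.

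Let $N$ be a finite bimodule which contains $1$ and $x$ and generates $Q$. The ring $R=\bigcup N^j$ has finite rank as a right $K[x]$-module, by linear growth. Thus $RK(x)$ is a finite-dimensional right $K(x)$-space. It is stable under left multiplication by $R$, hence by $Q$, so it equals $Q$. A division ring of finite dimension over a commutative subfield is finite over its center.
\end{proof}

\section{Proof of Theorem \ref{thm.one}} \label{sec.one}
Assume that $Q$ is not finite over its center. By Corollary \ref{cor.centralizer}, a maximal subfield of $C$ is a finite extension of $K$. {\it From now on $K$ denotes this larger field.} Then
\begin{itemize}
\item $K$ is its own centralizer in $Q$,
\item $Q$ is generated by a finite $K$-bimodule $N$ containing $1$, and
\item every finite $K$-bimodule $N'\subset Q$ satisfies $\rdim N'^j=O(j)$.
\end{itemize}

\subsection{The group of supports}
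Let $\Omega$ be an algebraic closure of $K$, and put $U=\Aut(\Omega/K)$ and $P=Q\otimes_K\Omega$. As in the proof of Lemma \ref{lem.affine}, $P$ is a simple $Q$-$\Omega$-bimodule with endomorphism ring $\Omega$. Call two subfields of $\Omega$ {\it commensurable} if their compositum is finite over both.

Let $\Gamma$ be the group of those $g\in\Aut\Omega$ for which $gK$ is commensurable with $K$ and $P$ admits a $Q$-linear, $g$-semilinear bijection $\theta_g$. It contains and commensurates $U$, so it is a totally disconnected locally compact group with $U$ as a compact open subgroup.

A {\it $g$-eigenvector} is a nonzero $v\in P$ with $av=vg(a)$ for all $a\in K$. Given one, $q\otimes\omega\mapsto qvg(\omega)$ is a $g$-semilinear endomorphism of $P$, which is bijective by simplicity. For $g\in\Gamma$, the $g$-eigenvectors are the nonzero elements of $\theta_g(1\otimes\Omega)$, because $K$ is its own centralizer.

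For a finite bimodule $N'\subset Q$, let $\supp N'$ be the set of $g\in\Aut\Omega$ having an eigenvector in $N'\otimes_K\Omega$. This is a subset of $\Gamma$ consisting of at most $\rdim N'$ cosets $gU$. Every eigenvalue $K\rightarrow\Omega$ of $N'\otimes_K\Omega$ is the restriction of one of its elements. Conversely, each $g\in\Gamma$ lies in some support, since the coordinates of an eigenvector, with respect to a $K$-basis of $\Omega$, span a finite bimodule. Finally,
\begin{equation} \label{eq.supp}
(\supp N'')(\supp N')\subset\supp(N'N'').
\end{equation}
Indeed, if $g\in\supp N''$, then $N'N''\otimes_K\Omega$ contains $\theta_g(N'\otimes_K\Omega)$, and $\theta_g$ takes $h$-eigenvectors to $gh$-eigenvectors.

Let $\Gamma_0$ be the subgroup generated by $\supp N$. It contains $U$.

\begin{proposition} \label{prop.field}
There is a $\Gamma_0$-stable subfield $F\subset\Omega$, commensurable with $K$, such that $\Aut(\Omega/F)\subset\Gamma_0$ and the image $G$ of $\Gamma_0$ in $\Aut F$ is trivial, infinite cyclic or infinite dihedral.
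\end{proposition}

\begin{proof}
A compact symmetric generating set $\mathcal{T}$ of $\Gamma_0$, containing $1$, lies in some $\supp N'$. By (\ref{eq.supp}), $\mathcal{T}^j\subset\supp N'^j$. So $\Gamma_0$ has at most linear growth.

A compactly generated locally compact group of polynomial growth has a compact normal subgroup with Lie quotient \cite{Lo}. Here the quotient is totally disconnected, hence discrete. A finitely generated group of at most linear growth is virtually cyclic \cite{WD}. Enlarging the subgroup, we obtain a compact open normal subgroup $\Delta\subset\Gamma_0$ such that $G=\Gamma_0/\Delta$ is trivial, $\ZZ$ or $D_\infty$.

Choose a finite extension $K_1/K$ with $\Aut(\Omega/K_1)\subset\Delta$. Replacing $K_1$ by the compositum of its finitely many $\Delta$-conjugates, we may assume it is $\Delta$-stable. Then $F_0=K_1^\Delta$ is commensurable with $K$, and $\Aut(\Omega/F_0)=\Delta$. The perfect closure $\Omega^\Delta$ of $F_0$ is $\Gamma_0$-stable, and $G$ acts faithfully on it. In characteristic zero we take $F=F_0$.

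In characteristic $p$, let $F_j$ be the compositum of the fields $gF_0$, $g\in\mathcal{T}^j$. For such $g$ we have $[K\cdot gK:K]\leq\rdim N'^j$. So $F_0\cdot gF_0$ is purely inseparable of degree $O(j)$ over $F_0$. Hence $F_j\subset F_0^{1/q}$ for a power $q=O(j)$ of $p$. As $[F_0:F_0^p]<\infty$, the degrees $[F_j:F_0]$ grow at most polynomially. They cannot double at every step, so $F_{j+1}=F_j$ for some $j$. We take $F=F_j$.
\end{proof}

\subsection{The crossed product}
Put $K'=KF$, $m=[K':K]$ and $P'=Q\otimes_KK'$. Let $\Sigma=\End_Q(P')$, acting on the right. A basis of $K'$ over $K$ identifies $\Sigma$ with $M_m(Q)$, and then $F\subset K'\subset M_m(K)$.

The entries of a finite $F$-subbimodule $Y\subset\Sigma$ generate a finite $K$-bimodule, since $K'YK'$ is finite. Consequently
\begin{equation} \label{eq.growthF}
\rdim_FY^j=O(j).
\end{equation}

Let $E=\End_{Q\text{-}F}(P')$ be the centralizer of $F$ in $\Sigma$. The $Q$-$K'$-bimodule $P'$ is simple, so it is the sum of the $K'$-multiples of any simple $Q$-$F$-subbimodule. Thus $P'$ is isotypic over $Q$-$F$, and $E$ is simple artinian. Moreover $E=\Hom_{Q\text{-}K'}(P'\otimes_FK',P')$ is finite-dimensional over $F$.

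As a $Q$-$F$-bimodule, $P$ is a direct sum of copies of $P'$. The maps $\theta_g$ therefore show that the simple constituent of $P'$, and hence $P'$ itself, is isomorphic to its twist by any $g\in G$. This gives units $t_g\in\Sigma$ with $at_g=t_gg(a)$ for $a\in F$. The sum $\bigoplus_{g\in G}Et_g$ is direct, and it is a crossed product.

Say that $u\in\Sigma$ has {\it order} at most $j$ if all its $(j+1)$-fold commutators with elements of $F$ vanish. Let $\mathcal{D}$ be the set of elements of finite order. As a $K'$-bimodule, $M_m(N)\cong K'\otimes_KN\otimes_KK'$. So the eigenvalues of the left action of $K'$ on $M_m(N)\otimes_{K'}\Omega$ are restrictions of elements of $\supp N$. Each composition factor of $M_m(N)$ as an $F$-bimodule is thus isomorphic to some $Ft_g$. Primary decomposition gives
\begin{equation} \label{eq.decomp}
M_m(N)\subset\bigoplus_{g\in G}\mathcal{D}t_g.
\end{equation}

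\begin{proposition} \label{prop.lambda}
After replacing $F$ by some $F^{p^e}$ in characteristic $p$, the set $M_m(N)$ lies in a subring $\Lambda\subset\Sigma$ of one of the following forms:
\begin{enumerate}
\item $\Lambda=\bigoplus_{g\in G}Et_g$, or
\item $\Lambda=E[y;\delta]$, where the characteristic is zero and $\delta$ restricts to a nonzero derivation of $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
In characteristic $p$, an element of order less than $p^e$ commutes with $F^{p^e}$. Only elements of bounded order occur in (\ref{eq.decomp}). So, for $e$ large, (1) holds with $E$ the centralizer of $F^{p^e}$. We keep $K'$, $\Sigma$ and the $t_g$ unchanged. The argument above shows that the new $E$ is again simple and finite-dimensional over $F^{p^e}$.

Suppose the characteristic is zero. If $\mathcal{D}=E$ then (1) holds, so assume $\mathcal{D}\neq E$. Each $F$-embedding $K'\rightarrow\Omega$ extends to an element of $\Gamma$. Hence $P'\otimes_F\Omega$ is a direct sum of copies of $P$, and $E\otimes_F\Omega$ is a matrix algebra over $\Omega$. Thus $E$ has center $F$.

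Let $\mathcal{D}_1$ be the set of elements of order at most one. The map $y\mapsto[y,-]$ embeds $\mathcal{D}_1/E$ as an $E$-subbimodule of $\Der(F,E)=E\otimes_F\Der(F)$. Since $E$ is central simple, the image is $E\otimes_F\mathfrak{g}$ for a nonzero $F$-subspace $\mathfrak{g}\subset\Der(F)$.

The {\it symbol} of an element $u$ of order at most $j$ is the function
$$
(a_1,\ldots,a_j)\mapsto[\cdots[u,a_1],\ldots,a_j]
$$
from $F^j$ to $E$. Suppose $y_1,y_2\in\mathcal{D}_1$ lift independent elements of $\mathfrak{g}$. Taking symbols shows that the monomials $y_1^iy_2^l$ are independent over $E$. This contradicts (\ref{eq.growthF}) for $Y=F+Fy_1+Fy_2$. So $\mathfrak{g}=F\delta$.

Let $y$ lift $\delta$. Then $[y,E]\subset E$, and the powers of $y$ are independent over $E$. If $g\in G$ had infinite order, the elements $y^it_g^l$ would be independent, again contradicting (\ref{eq.growthF}). So $G$ is trivial. Finally, a symbol lies in $E\delta$ as a function of each variable separately. Hence it equals $e\delta(a_1)\cdots\delta(a_j)$ for some $e\in E$, which is the symbol of $ey^j/j!$. By induction on the order, $\mathcal{D}=E[y;\delta]$. Now (2) follows from (\ref{eq.decomp}).
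\end{proof}

\subsection{End of the proof}
An artinian subring of $\Sigma$ containing $M_m(N)$ contains the standard matrix units. So it is $M_m(Q')$ for a division subring $Q'\supset N$, and therefore equals $\Sigma$. In particular $\Lambda\neq E$, since $Q$ is not finite over its center.

Write $E=M_l(E')$ with $E'$ a division ring. Altering the $t_g$, or $y$, by elements of $E$, we may assume that they commute with the matrix units of $E$. Then $\Sigma=M_l(\Sigma')$ and $\Lambda=M_l(\Lambda')$, where $\Lambda'$ is one of
$$
E'[y;\delta],\qquad E'[t^{\pm1};\sigma],\qquad E'*D_\infty.
$$
In the last two cases the group acts faithfully on the center of $E'$. The first two rings are simple noetherian domains. The third is free of rank two over a subring of the second kind. By Lemma \ref{lem.units}, the artinian quotient ring of $\Lambda'$ embeds in $\Sigma'$. By the previous paragraph it equals $\Sigma'$. This proves the last assertion of Theorem \ref{thm.one}.

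Proposition \ref{prop.lines} now provides a simple artinian subring $E^\sharp\subset\Sigma$, containing $F$ and finite over it, and an idempotent $\epsilon\in E^\sharp$, primitive in $\Sigma$. The ring $\epsilon\Sigma\epsilon$ is a function field of a line with $H_{00}=\epsilon E^\sharp\epsilon$, and both base rings of this line are centrally finite.

It remains to compare $H_{00}$ with $D$. Choose $c\in e_{11}\Sigma\epsilon$ and $c'\in\epsilon\Sigma e_{11}$ with $cc'=e_{11}$ and $c'c=\epsilon$. Identify $\epsilon\Sigma\epsilon$ with $e_{11}\Sigma e_{11}=Q$ by $x\mapsto cxc'$. Both $D$ and $K$ are finite over the center of $D$, and both $K'$ and $E^\sharp$ are finite over $F$. Hence $e_{11}M_m(DK)E^\sharp c'$ is a nonzero finite $D$-$H_{00}$-subbimodule of $Q$. This completes the proof. \qed

\section{Noncommutative forms of plane curves} \label{sec.forms}
We now construct the ring of Theorem \ref{thm.two}. Let $S=\CC[x_0,x_1,x_2]$ and $B=S/(f)$. Each projection of $X$ from a point defines a correspondence on $X$. We attach to it a bimodule which is free on both sides, and then invert the generators of these bimodules in their tensor algebra.

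We may assume that the coefficient of $x_0^d$ in $f$ is $1$. Let $k_0\subset\CC$ be a countable algebraically closed field over which $f$ is defined, and let $\eta\in\CC$ be transcendental over $k_0$. After scaling $x_1$ and $x_2$ by $\eta^d$, we have
\begin{equation} \label{eq.degenerate}
f=x_0^d+\sum_{i=1}^d\eta^{di}f_i,\qquad f_i\in k_0[x_0,x_1,x_2].
\end{equation}
Put $\mathfrak{o}=k_0[\eta]_{(\eta)}$.

\subsection{The bimodules}
For $\alpha,\beta\in\ZZ$, consider the point $p=(1:\alpha:\beta)$. It is not on $X$, by (\ref{eq.degenerate}). Use the coordinates $s=x_1-\alpha x_0$, $t=x_2-\beta x_0$ and $u=x_0$. Every form of degree $d$ over $k_0$ is a sum of $d$th powers of linear forms. So we can write
$$
f(s,t,u')-f(s,t,u)=\sum_{i=1}^r\lambda_i^d.
$$
Here $\lambda_1=u'$ and $\lambda_2=\xi u$ with $\xi^d=-1$. The other $\lambda_i$ are linear forms in $s,t,u,u'$ with coefficients in $\eta k_0[\eta]$.

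Let $\zeta$ be a primitive $d$th root of unity. Choose square matrices $\gamma_i$ over $k_0$ with $\gamma_i^d=1$ and $\gamma_i\gamma_j=\zeta\gamma_j\gamma_i$ for $i<j$, for instance from the regular representation of the algebra with these relations. By the quantum binomial theorem, $\Theta=\sum\gamma_i\lambda_i$ satisfies
$$
\Theta^d=\bigl(f(s,t,u')-f(s,t,u)\bigr)\cdot1.
$$
Let $N_p$ be the cokernel of $\Theta$ over $\CC[s,t,u,u']$. We regard it as a graded $S$-bimodule, with $u$ acting by $u'$ on the left and by $u$ on the right. Let $V_p$ be its part of degree zero. These objects are defined over $\mathfrak{o}$.

\begin{lemma} \label{lem.bimodules}
The bimodule $N_p$ has the following properties.
\begin{enumerate}
\item Already over $\mathfrak{o}$, we have $N_p=V_p\otimes S=S\otimes V_p$, and $f$ acts centrally.
\item The support of $N_p$ is the set of pairs of points of $\CC^3$ at which $s$, $t$ and $f$ agree.
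\item There is a $k_0$-rational basis $\mathfrak{X}_p$ of $V_p$ with the following property. For each $v\in\mathfrak{X}_p$ there is $\tau_v\in GL_3(k_0)$ such that $va\equiv\tau_v(a)v$ modulo $\eta$, for all $a\in k_0[x_0,x_1,x_2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients of $u'$ and $u$ in $\Theta$ are congruent to $\gamma_1$ and $\xi\gamma_2$ modulo $\eta$. So they are invertible over $\mathfrak{o}$, which gives freeness on both sides. The formula for $\Theta^d$ gives the rest of (1) and, on taking determinants, (2). Modulo $\eta$, the relations read $u'v=u\cdot\gamma v$ with $\gamma=-\xi\gamma_2\gamma_1^{-1}$. Since $u'^d=u^d$ on the reduction, $\gamma^d=1$. A basis of eigenvectors of $\gamma$ satisfies (3).
\end{proof}

Let $N$ be the direct sum of all the $N_p$ and of countably infinitely many copies of the trivial bimodule $S$. Let $\mathfrak{X}$ be the union of the $\mathfrak{X}_p$ and of the generators of these copies. We call the latter the {\it trivial letters}.

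Put $\mathcal{F}=\CC\langle\mathfrak{X}\rangle$, and let $T$ be the tensor algebra of $N$ over $S$, graded with $\mathfrak{X}$ in degree zero. Then $f$ is central in $T$, and
$$
T_n=S_n\otimes\mathcal{F}=\mathcal{F}\otimes S_n.
$$

\subsection{Passing to the free field}
We use the following facts from \cite[Chapters 4--6]{Co}. An $n\times n$ matrix is {\it full} if it is not a product of an $n\times(n-1)$ and an $(n-1)\times n$ matrix. The tensor ring of a bimodule over a division ring is a fir. Universally inverting the full matrices over a fir embeds it in a division ring.

For $\mathcal{F}$ this division ring is the free field $D$, and for $k_0\langle\mathfrak{X}\rangle$ we denote it by $D^0$. Their centers are $\CC$ and $k_0$. The ring $D^0\otimes_{k_0}\CC$ is a simple Ore domain with quotient ring $D$. If $D'\subset D$ is generated by some of the letters and $x$ is another letter, then $D'$ and $x$ generate the coproduct $D'*_\CC\CC[x]$. Since $\mathcal{F}\rightarrow D$ is a universal localization, $D\otimes_\mathcal{F}D=D$ and $\Tor_1^\mathcal{F}(D,D)=0$ \cite[Chapter 4]{Sc}.

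\begin{proposition} \label{prop.extend}
The left action of $\mathcal{F}$ on $T_n\otimes_\mathcal{F}D$ and the right action of $\mathcal{F}$ on $D\otimes_\mathcal{F}T_n$ extend to actions of $D$.
\end{proposition}

\begin{proof}
By symmetry, it suffices to treat the left action. In the monomial basis of $S_n$ it is a homomorphism $\rho:\mathcal{F}\rightarrow M_e(\mathcal{F})$ defined over $\mathfrak{o}$, where $e=\dim S_n$. By Lemma \ref{lem.bimodules}(3), its reduction $\bar\rho$ modulo $\eta$ sends each letter $v$ to $\tau(v)v$, with $\tau(v)\in GL_e(k_0)$.

Extend $\tau$ to a representation of the free group $\Phi$ on $\mathfrak{X}$, and choose a bi-invariant ordering of $\Phi$. The formula
$$
\sum a_gg\mapsto\sum a_g\tau(g)g
$$
extends $\bar\rho$ to a homomorphism $k_0((\Phi))\rightarrow M_e(k_0((\Phi)))$ of Malcev--Neumann series rings. By Lewin's theorem \cite{Le}, the division subring of $k_0((\Phi))$ generated by $k_0\langle\mathfrak{X}\rangle$ is $D^0$. Hence $\bar\rho$ takes every full matrix $Y$ over $k_0\langle\mathfrak{X}\rangle$ to a matrix invertible over $D^0$.

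It follows that $\rho(Y)$ is invertible over $D^0[[\eta]]$, and therefore over $D^0(\eta)\subset D$. So $\rho$ extends to a map $D^0\rightarrow M_e(D)$, and by $\CC$-linearity to $D^0\otimes_{k_0}\CC$. By Lemma \ref{lem.units}, it extends to $D$.
\end{proof}

Put $\mathcal{S}_n=D\otimes_\mathcal{F}T_n\otimes_\mathcal{F}D$. By Proposition \ref{prop.extend},
$$
\mathcal{S}_n=T_n\otimes_\mathcal{F}D=D\otimes_\mathcal{F}T_n.
$$
Therefore $\mathcal{S}_m\otimes_D\mathcal{S}_n=D\otimes_\mathcal{F}T_m\otimes_\mathcal{F}T_n\otimes_\mathcal{F}D$, and the multiplication of $T$ makes $\mathcal{S}=\bigoplus\mathcal{S}_n$ a graded ring. We have $\mathcal{S}=S\otimes D=D\otimes S$. The element $f$ commutes with $\mathcal{F}$, hence with $D$, so it is central and regular. We define
\begin{equation} \label{eq.A}
A=\mathcal{S}/(f)=B\otimes D=D\otimes B.
\end{equation}
This ring is generated by $A_0=D$ and $A_1$, and $\ldim A_n=\rdim A_n=\dim B_n$.

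\section{Proof of Theorem \ref{thm.two}} \label{sec.two}

\subsection{Ideals}

\begin{lemma} \label{lem.ideals}
Let $J$ be a nonzero graded left or right ideal of $A$ which is also a $D$-subbimodule. Then $J_n=A_n$ for $n\gg0$.
\end{lemma}

\begin{proof}
Fix a basis $(b_i)$ of $B_n$, and take the right $D$-basis of $J_n$ in reduced echelon form. Let $y=\sum b_ic_i$ be a member of it. The $c_i$ lie in a division ring generated by finitely many letters. Let $x$ be a trivial letter not among them. The element
$$
xy-yx=\sum b_i(xc_i-c_ix)
$$
of $J_n$ has zero coordinates at all pivots, so it vanishes. Hence $c_i\in\CC$. This shows that $J=ID$, where $I=J\cap B$ is a nonzero graded ideal of $B$.

Put $\bar N_p=N_p/fN_p=V_pB=BV_p\subset A$. Then $V_pI\subset ID\cap BV_p=IV_p$, so $I$ annihilates $\bar N_p/I\bar N_p$ on the right. By Lemma \ref{lem.bimodules}(2), if $I$ vanishes at a point $a\in X$, then it vanishes at every point of $X$ on the line joining $a$ to $p$.

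As $p$ varies we obtain infinitely many lines through $a$. All but finitely many meet $X$ in another point, because $X$ is irreducible and so has multiplicity less than $d$ at $a$. But $I$ has only finitely many zeros on $X$. Hence it has none, and $I_n=B_n$ for $n\gg0$.
\end{proof}

\begin{proposition}
The ring $A$ is a domain, and hence a curve over $D$.
\end{proposition}

\begin{proof}
Let $\mathbb{K}$ be the fraction field of $B$, and put $\bar N=N/fN$ and $\bar T=T/(f)\subset A$. Each $\bar N_p$ is free of finite rank on both sides over $B$, so $\bar N\otimes_B\mathbb{K}=\mathbb{K}\otimes_B\bar N$. The tensor ring of this $\mathbb{K}$-bimodule is a fir
$$
T_\mathbb{K}=\bar T\otimes_B\mathbb{K}=\mathbb{K}\otimes_B\bar T.
$$

We claim that a full $n\times n$ matrix $Y$ over $\mathcal{F}$ remains full over $T_\mathbb{K}$. Otherwise, clearing denominators gives $bYb'=Y_1Y_2$, where $b,b'\in B$ are nonzero, $Y_1$ and $Y_2$ have entries in $\bar T$, and $Y_2$ has $n-1$ rows. Left multiplication by $bYb'$ is injective on $A^n$, by (\ref{eq.A}). So, for some $c$ and all $j$, the matrix $Y_2$ embeds the right $D$-space $(A_{\leq j})^n$ in $(A_{\leq j+c})^{n-1}$. This is impossible for large $j$.

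Let $\mathbb{U}$ be the division ring obtained by inverting the full matrices over $T_\mathbb{K}$. By the claim, $\mathcal{F}\rightarrow\mathbb{U}$ extends to $D$. The resulting map $A=\bar T\otimes_\mathcal{F}D\rightarrow\mathbb{U}$ is left $\bar T$-linear, and it is left $D$-linear because $D\otimes_\mathcal{F}D=D$. So it is a ring homomorphism, and it is injective on $B$. The homogeneous elements of its kernel span a graded ideal, which is zero by Lemma \ref{lem.ideals}. Thus products of nonzero homogeneous elements of $A$ are nonzero.
\end{proof}

\subsection{Proof of Theorem \ref{thm.two}(2) and (3)}

\begin{lemma} \label{lem.maximal}
Let $Y\subset Q_n$ be a $D$-subbimodule which is finite-dimensional on at least one side. Then $Y\subset A_n$.
\end{lemma}

\begin{proof}
By symmetry, assume $\ldim Y<\infty$. Then $\{a\in A:Ya\subset A\}$ is a nonzero graded right ideal and a left $D$-subspace. By Lemma \ref{lem.ideals}, it contains some $B_{\geq m}$. For $y\in Y$, the map $b\mapsto yb$ is a homomorphism of right $B$-modules $B_{\geq m}\rightarrow A$. Since $A$ is free over $B$ and $B$ has depth two, $\Ext^1_B(B/B_{\geq m},A)=0$. So this map is left multiplication by some $a\in A$, and $y=a$.
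\end{proof}

If $c$ is central in $Q$, then $Dc$ is a finite bimodule. Hence $c$ lies in $D$, and so in its center $\CC$. This proves (2). Since $d\geq3$, we have $\rdim A_1=3$ and $\rdim A_2=6$. So (3) follows from Lemma \ref{lem.maximal} and Corollary \ref{cor.obstruction}.

\subsection{Proof of Theorem \ref{thm.two}(1)}
The assertion about ideals is contained in Lemma \ref{lem.ideals}. We show that $A$ is right noetherian, the other side being symmetric. For finite-dimensional right $D$-subspaces $V\subset Q_n$ put $\partial V=\rdim VA_1-\rdim V$. Then $\partial A_n=d$ for $n\geq d$.

We first show that $\partial$ is nonnegative, by a minimality argument in the manner of Petridis \cite{Pe}. Otherwise choose $V$ of least dimension with $\partial V<0$. After translating, $V\subset A_m$ for some $m$. If $qV\not\subset W$, then (\ref{eq.submod}) gives
$$
\partial(W+qV)\leq\partial W+\partial V-\partial(W\cap qV)<\partial W.
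$$
So $\partial$ is negative on every nonzero finite sum of translates of $V$ of the same degree. But $A_nV$ is such a sum, and $A_nV=A_{n+m}$ for $n\gg0$ by Lemma \ref{lem.ideals}. This is a contradiction.

Hulls therefore exist. The hull of $A_d$ is a $D$-bimodule, so it equals $A_d$ by Lemma \ref{lem.maximal}. Thus $\partial V\geq d$ whenever $V$ contains a translate of $A_d$.

Let $J$ be a nonzero graded right ideal. For large $n$ the last remark applies to $J_n$, and so
$$
\rdim(A_{n+1}/J_{n+1})\leq\rdim(A_{n+1}/J_nA_1)\leq\rdim(A_n/J_n).
$$
These numbers stabilize, so $J_{n+1}=J_nA_1$ for $n\gg0$. Hence every graded right ideal is finitely generated, and $A$ is right noetherian.

\subsection{Proof of Theorem \ref{thm.two}(4)}
Let $X$ be smooth. Let ${\sf Proj}\,A$ be the category of graded right $A$-modules modulo torsion, with quotient functor $\pi$. By (\ref{eq.A}), both $-\otimes_BA$ and restriction to $B$ are exact and preserve torsion modules. So they induce exact adjoint functors between ${\sf Qcoh}\,X$ and ${\sf Proj}\,A$, and
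\begin{equation} \label{eq.adjoint}
\Ext^i(\pi(L\otimes_BA),\pi L')\cong\Ext^i_X(\widetilde L,\widetilde{L'})
\end{equation}
for every graded $B$-module $L$ and graded $A$-module $L'$. These groups vanish for $i\geq2$. Taking $L=B$ and $L'=A=D\otimes B$ gives $\Ext^1(\mathcal{O},\mathcal{O})\cong D\otimes H^1(X,\mathcal{O}_X)$, which has left dimension $g$.

Now let $L$ be a graded $A$-module. Apply $-\otimes_\mathcal{F}D$ to its standard resolution over the tensor algebra $\bar T$. Since $L\otimes_\mathcal{F}D=L$ and $\Tor_1^\mathcal{F}(L,D)=0$, we get an exact sequence
$$
0\rightarrow L\otimes_B\bar N\otimes_BA\rightarrow L\otimes_BA\rightarrow L\rightarrow0.
$$
By (\ref{eq.adjoint}), $\Ext^3$ vanishes on ${\sf Proj}\,A$.

Suppose $L$ is finitely generated. For $m\gg0$ the module $L_{\geq m}$ has zero socle, so the Koszul complex gives
$$
\Tor_3^\mathcal{S}(L_{\geq m},D)=\Tor_3^S(L_{\geq m},\CC)=0.
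$$
Its minimal free resolution over $\mathcal{S}$ therefore has length at most two. As $f$ is central and regular, up to a shift of degree we have
$$
\Ext^2_A(L_{\geq m},A)\cong\Ext^3_\mathcal{S}(L_{\geq m},\mathcal{S})=0.
$$
Since $A$ is noetherian, $\Ext^2(\pi L,\mathcal{O}(n))$ is the direct limit over $m$ of the degree $n$ parts of these groups \cite[Proposition 7.2]{AZ}. So it is zero. Every object of ${\sf proj}\,A$ is a quotient of a finite sum of objects $\mathcal{O}(n)$, and $\Ext^3$ vanishes. Hence $\Ext^2$ vanishes on ${\sf proj}\,A$. \qed

\section{An application} \label{sec.app}
We conclude by proving Corollary \ref{cor.artin}. The ring $R$ is an Ore domain, since it has polynomial growth. Let $Q$ be its quotient ring and put $K=k(x)$. By hypothesis, there is a finite-dimensional generating subspace $V\subset R$, containing $1$ and $x$, with $k[x]V=Vk[x]$.

The finite-dimensional right $K$-space $VK$ is stable under left multiplication by $k[x]$, hence by $K$. By symmetry, $N=VK=KV$ is a finite $K$-bimodule, and $N^n=V^nK=KV^n$. If $v_1,\ldots,v_r\in V^n$ are right independent over $K$, then the elements $v_ix^j$ with $0\leq j\leq n$ lie in $V^{2n}$ and are independent over $k$. Thus
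$$
\rdim N^n\leq\frac{\dim_kV^{2n}}{n+1}=O(n),
$$
and likewise on the left. So the Rees ring $\bigoplus_{n\geq0}N^nz^n\subset Q[z]$ is a curve over $K$ with function field $Q$. In characteristic $p$ we have $[K:K^p]=p$, and Theorem \ref{thm.one} applies in every characteristic. \qed

\medskip

The hypothesis on $x$ holds whenever the derivation $[x,-]$ of $R$ is locally finite.

\end{document}
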